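\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\Xc}{X^{\mathrm{coarse}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
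\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Notations}[theorem]{Notations}
\numberwithin{equation}{section}

\begin{document}

\title[Rational points of equivariant stacks]{The Batyrev--Manin conjecture for stacky equivariant compactifications of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the asymptotic formula conjectured by Darda and Yasuda for all smooth projective Deligne--Mumford stacks which are two-sided equivariant compactifications of a connected linear group, possibly with a finite commutative generic stabilizer. The group, the number field and the big height are arbitrary. We also obtain the multi-height asymptotic formula, with a Tamagawa number as leading constant. The proof uses an integral parametrization of local points in which the twisted sectors become ordinary boundary divisors, and the decay of the Hecke operators attached to these divisors.
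\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conjectures of Batyrev, Franke, Manin, Tschinkel and Peyre \cite{FMT,BM,Pe1} express the growth of the number of rational points of a variety in terms of its effective cone and of an adelic volume. Peyre \cite[Question 4.8]{Pe2} later asked for a finer count, in which the heights relative to all line bundles are prescribed simultaneously.

Ellenberg, Satriano and Zureick-Brown \cite{ESZ} and Darda and Yasuda \cite{DY1} carried this programme over to Deligne--Mumford (DM) stacks, where it also contains Malle's conjecture. Darda and Yasuda predict an asymptotic formula outside a thin set, first for Fano stacks \cite[Conjecture 5.6]{DY1} and then for big heights in general \cite[\S9]{DY1}. The main families for which the prediction is known come from commutative groups. They are the weighted projective stacks \cite{Da}, the classifying stacks of finite commutative group schemes \cite{DY3}, and the split toric stacks over $\Q$ with the orbifold anticanonical height \cite{DY2}. For the last family, Bongiorno \cite{Bo1} proved the multi-height formula and computed its constant, whose local factors obey a mass formula similar to that of Loughran and Santens \cite{LS}. In \cite{Bo2} he deduced the anticanonical count from it.

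For varieties, harmonic analysis reaches well beyond tori \cite{BT}. It applies to vector groups \cite{CLT}, to wonderful compactifications of semisimple groups \cite{STT,GMO} and to unipotent groups \cite{ST}. Very recently, Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} proved the anticanonical and multi-height formulas for varieties which are one-sided compactifications of solvable groups (with a normal crossings hypothesis in the mixed case) or of semisimple groups (using a case of Vojta's height inequality).

In this article we prove the conjectured formula for stacks, for all connected linear groups and all big heights. Let $F$ be a number field.

\begin{definition}
A \emph{stacky group} over $F$ is a quotient $\cG=[G/Z]$, where $G$ is a connected linear algebraic group and $Z$ is a quasi-trivial torus acting through a central homomorphism $\varphi:Z\to G$ with finite kernel $A$. An \emph{equivariant compactification} of $\cG$ is a nice stack $X$ containing $\cG$ as an open substack, such that the translation map $G\times\cG\times G\to\cG$ extends to a morphism $G\times X\times G\to X$.
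\end{definition}

The case $Z=1$ is that of ordinary groups. The definition covers all toric stacks, split or not, the stacks $BA$, and the orbifold compactifications of reductive groups of Martens and Thaddeus \cite{MT}. It is stable under root constructions and weighted blow-ups along suitable invariant centres. Nothing is assumed about the singularities of the boundary, and its stabilizers need not be commutative. An example is the canonical stack of the quartic del Pezzo surface of type $\mathbf D_5$, which compactifies $\Ga^2$ (see \cite{DL}).

\begin{theorem}\label{thm_main}
Let $X$ be an equivariant compactification of a stacky group $\cG$ over $F$. Let $L\in\Pic_{\orb}(X)_\R$ be big and let $H$ be any height associated with $L$. There is a constant $c>0$ such that
\[
\sharp\{x\in\cG(F)\mid H(x)\leqslant B\}\underset{B\to+\infty}{\sim}c\,B^{a(L)}(\log B)^{b(L)-1}.
\]
\end{theorem}

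Thus the formula of Darda and Yasuda holds with the boundary as exceptional set. Their conjecture for Fano stacks is contained in the next statement, in which $X$ need not be Fano.

\begin{cor}\label{cor_fano}
Let $\gamma$ be a real function on the twisted sectors with $\age+\gamma\geqslant1$, and let $j$ be the number of twisted sectors where equality holds. If $\dim X=0$, assume $j\geqslant 1$. For $L=(\omega_X^{-1},\gamma)$, the above count is equivalent to $cB(\log B)^{\rho(X)+j-1}$, where $\rho(X)$ is the Picard number.
\end{cor}

Our second theorem answers Peyre's question for these stacks. Let $h$ be the multi-height map, and let $du$ be the Haar measure on $\Pic_\orb(X)^\vee_\R$ fixed in \S\ref{ss_boundary}.

\begin{theorem}\label{thm_multi}
Let $\mathrm D\subset\Pic_\orb(X)_\R^\vee$ be compact with negligible boundary, and let $u_0$ lie in the interior of $\Eff_\orb(X)^\vee$. Then
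\[
\lim_{B\to+\infty}\frac{\sharp\{x\in\cG(F)\mid h(x)\in \mathrm D+\log(B)u_0\}}{B^{\langle\omega_{X,\orb}^{-1},u_0\rangle}}
=\tau_\orb(X)\int_{\mathrm D}e^{\langle\omega_{X,\orb}^{-1},u\rangle}du,
\]
where $\tau_\orb(X)>0$ is given in Definition \ref{def_tamagawa}. For $L=\omega_{X,\orb}^{-1}$ we have $a(L)=1$ and $b(L)=\dim\Pic_\orb(X)_\R$, and the constant of Theorem \ref{thm_main} is
\[
c=\frac{\tau_\orb(X)}{(b(L)-1)!}\int_{\Eff_\orb(X)^\vee}e^{-\langle\omega_{X,\orb}^{-1},u\rangle}du.
\]
\end{theorem}

The proof has two main ingredients. The first replaces the extended universal torsor of \cite{Bo1}, and it exists for every nice stack. It is a smooth stack $W$ over the affine line, with general fibre $X$, whose special fibre has one component for each sector. At a good place, the local points of $X$ are exactly the integral points of $W$ above a uniformizer. The construction is a global variant of the untwisting stacks of Yasuda \cite{Ya}; see also \cite{SU}. For an equivariant compactification, $W$ is a partial compactification of $\cG\times\A^1$ on which sectors and boundary divisors can be treated alike.

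The second ingredient is analytic. The local points meeting one boundary divisor of $W$ transversally define a Hecke operator. We show that the non-abelian part of the automorphic $L^2$-space is spanned by vectors on which one of these operators tends to zero. A typical point of large height meets each divisor at many primes, so no rate of decay is needed. This use of many primes is in the spirit of the criterion of Daboussi and K\'atai \cite{Ka}. Contraction by transverse contacts is used for solvable groups in \cite{TTT}. That paper also contains, for varieties, the boundary torus and the volume computation of our Section \ref{s_tamagawa}, and the unipotent case of the fibration of \S\ref{ss_face}. The passage from matrix coefficients to counting follows \cite{EM,GMO}.

The method gives no error term. It uses the actions on both sides, and it does not treat non-commutative generic stabilizers.

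\subsection{Terminology}

Following \cite{DY1}, a \emph{nice stack} is a smooth, separated, geometrically irreducible DM stack $X\neq\Spec F$ whose coarse space $\Xc$ is projective. Its \emph{sectors} are the connected components of the cyclotomic inertia stack $\mathcal I_\mu X$. Those different from $X$ are \emph{twisted}, and they form a set $\pi_0^*(\mathcal I_\mu X)$. We put
\[
\Pic_\orb(X)_\R=\Pic(X)_\R\oplus\R^{\pi_0^*(\mathcal I_\mu X)},\qquad \omega_{X,\orb}^{-1}=(\omega_X^{-1},1-\age).
\]
At almost every place $v$, the residue map $\psi_v$ assigns a sector to each $F_v$-point. A height associated with $(L_0,\gamma)$ is the product of a height for $L_0$ on $\Xc$ and of the factors $q_v^{\gamma(\psi_v(x))}$, where $\gamma$ vanishes on the untwisted sector. At finitely many places the exponent is replaced by any bounded continuous function.

Likewise, the degree of $(L_0,\gamma)$ on a stacky curve in $X_{\overline F}$ is the degree of $L_0$ plus the sum of the values of $\gamma$ at the stacky points. The cone $\Eff_\orb(X)$ consists of the classes of non-negative degree on all covering families of stacky curves \cite[\S8]{DY1}. A class $L$ in its interior is \emph{big}. In that case $a(L)$ is the least $a$ such that $aL-\omega_{X,\orb}^{-1}\in\Eff_\orb(X)$, and $b(L)$ is the codimension of the smallest face containing $a(L)L-\omega_{X,\orb}^{-1}$.

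\begin{Notations}
Points of stacks are taken up to isomorphism, and $\sharp$ counts a point $x$ with weight $1/|\Aut(x)|$. On $\cG(F)$ this weight is the constant $1/|A(F)|$. We write $\A_F$ for the adeles. At a finite place $v$ we have the ring $\cO_v$, a uniformizer $\pi$, and the residue field $k_v$ of cardinality $q=q_v$. The letter $S$ denotes a finite set of places containing the infinite ones. It is always large enough for the finitely many algebraic objects under discussion to spread out over $\cO_S$ with their properties. Implied constants never depend on $v$.
\end{Notations}

\subsection{Outline of the article}

Section \ref{s_param} constructs $W$. Section \ref{s_picard} computes the orbifold effective cone and attaches a normal subgroup of $G$ to each face. Section \ref{s_tamagawa} deals with local and adelic volumes, and Section \ref{s_hecke} with Hecke operators. The theorems are proved in Section \ref{s_count}.

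\section{Integral parametrization of the points of a nice stack}\label{s_param}

In this section $X$ is any nice stack, spread out to a smooth proper stack over $\cO_S$. Let $r$ be a multiple of the orders of its stabilizers, invertible in $\cO_S$.

\begin{definition}
For an $\cO_S$-scheme $U$ with a function $t$, put
\[
U[t^{1/r}]=\bigl[\Spec\bigl(\cO_U[s]/(s^r-t)\bigr)/\mu_r\bigr].
\]
We let $W\to\A^1_{\cO_S}$ be the stack whose objects over $(U,t)$ are the morphisms $U[t^{1/r}]\to X$.
\end{definition}

Over $t\neq0$ we have $W=X\times\Gm$. Since $U$ is the coarse space of $U[t^{1/r}]$, there is a morphism $p:W\to\Xc$. Scaling $s$ gives an action of $\Gm$ on $W$ which extends $\lambda\cdot(x,t)=(x,\lambda^rt)$.

\begin{theorem}\label{thm_W}
The stack $W$ is a smooth DM stack of finite type over $\A^1_{\cO_S}$, and it has the following properties.
\begin{enumerate}
\item Restriction to $s=0$ maps the fibre $t=0$ smoothly onto $\mathcal I_\mu X$, with affine spaces as geometric fibres. So this fibre has one component $W_\sigma$ for each sector $\sigma$. Removing the twisted components from $W$ leaves $X\times\A^1$.
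\item We have $K_{W/\A^1}=p^*K_X+\sum_\sigma\age(\sigma)W_\sigma$, where $K_X$ is viewed as a $\Q$-divisor on $\Xc$.
\item Let $\cO$ be $\cO_v$ with $v\notin S$, or $\overline F[[z]]$. Let $K$ be its fraction field and $\pi$ a uniformizer. The groupoid of $\cO$-points of $W$ above $t=\pi$ is equivalent to the groupoid of $K$-points of $X$. The lift of $x\in X(K)$ reduces into $W_\sigma$, where $\sigma$ is the residue of $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apart from (3), the assertions are \'etale local on $\Xc$. We may therefore assume that $X=[V/\Gamma]$ with $V$ smooth and affine and $|\Gamma|$ dividing $r$, and that the base contains $\mu_r$.

For a homomorphism $\gamma:\mu_r\to\Gamma$, let $V_\gamma$ be the functor of $\gamma$-equivariant maps $\Spec\cO_U[s]/(s^r-t)\to V$. It is the fixed locus of $\mu_r$ in a Weil restriction of $V$ along a finite flat morphism. Hence it is a smooth affine scheme over $\A^1$. If $U$ is strictly henselian, every $\Gamma$-torsor on $U[t^{1/r}]$ is induced from the tautological $\mu_r$-torsor by some $\gamma$. The isomorphisms between two induced torsors are represented by an affine \'etale $U$-scheme, by the same construction with $\Gamma$ in place of $V$. It follows that $\bigsqcup_\gamma V_\gamma\to W$ is a representable \'etale cover. This proves the first assertion.

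Near a fixed point of $\gamma$ on $V$, choose \'etale coordinates $z_i$ which are eigenvectors for $\mu_r$. An equivariant map is given by $z_i=s^{ra_i}y_i$ with $y_i\in\cO_U$, where $0\leqslant a_i<1$ and $\sum a_i$ is the age. The $y_i$ are relative \'etale coordinates on $V_\gamma$. At $t=0$, restriction to $s=0$ forgets the $y_i$ with $a_i\neq0$. For trivial $\gamma$ we have $V_\gamma=V\times\A^1$. This gives (1), and (2) follows from $\bigwedge dz_i=t^{\sum a_i}\bigwedge dy_i$.

By the valuative criterion for tame proper stacks \cite{BV}, a $K$-point extends to a representable morphism from a root stack of $\Spec\cO$. The order of this root stack divides $r$, so the point extends to the $r$-th root stack. The latter is regular and $X$ has finite diagonal, so isomorphisms over $K$ extend uniquely. The last claim of (3) is the definition of the residue.
\end{proof}

\section{The orbifold Picard group of an equivariant compactification}\label{s_picard}

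From now on $X$ is an equivariant compactification of $\cG=[G/Z]$, and $\overline G=G/\varphi(Z)$. By Hilbert's theorem 90, $\cG(K)=G(K)/\varphi(Z(K))$ for every field $K\supset F$.

We may assume that \emph{the derived group of $G/R_u(G)$ is simply connected}. Indeed, pulling back a $z$-extension of $G/R_u(G)$ gives a central extension $G'\to G$ by a quasi-trivial torus which has this property. The torus $Z'=Z\times_GG'$ is quasi-trivial, because extensions of permutation lattices split, and $[G'/Z']=[G/Z]$.

\subsection{The boundary}\label{ss_boundary}

Since $\overline G$ is affine, $X\setminus\cG$ is a divisor. Let $\cA$ be the disjoint union of the set of its irreducible components and the set of twisted sectors. For a component $D$, let $W_D$ be the closure of $D\times\Gm$ in $W$. The group $G\times G$ acts on $W$ by functoriality, and
\[
W\setminus\bigcup_{\alpha\in\cA}W_\alpha=\cG\times\A^1.
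\]
We call $\alpha$ \emph{horizontal} if it is a divisor of $X$ and \emph{vertical} if it is a sector. Let $F_\alpha$ be the field of constants of $W_\alpha$, and $\ord_\alpha$ the order of vanishing along $W_\alpha$. As $G$ is connected, it preserves each geometric component $W_{\overline\alpha}$ of $W_\alpha$.

Write $p^*D=W_D+\sum_\sigma\theta_D(\sigma)W_\sigma$, and define classes in $\Pic_\orb(X)_\R$ by
\[
[D]=(\cO(D),-\theta_D),\qquad[\sigma]=(0,\mathbf 1_\sigma).
\]
Let $M=X^*(\overline G)_F\otimes\R$, where $X^*(\overline G)_F$ is the group of characters defined over $F$. The group $\Pic(\cG)$ is torsion, and the units on $\overline G$ are constant multiples of characters. We obtain an exact sequence
\[
0\to M\xrightarrow{(\ord_\alpha)}\R^\cA\to\Pic_\orb(X)_\R\to0.
\]
So $E=\Pic_\orb(X)^\vee_\R$ is the orthogonal complement of $M$ in $\R^\cA$. We put $E^+=E\cap\R_{\geqslant0}^\cA$. We give $M^\vee$ the measure for which the dual lattice of $X^*(\overline G)_F$ has covolume one. The measure $du$ on $E$ is the quotient of the Lebesgue measure of $\R^\cA$ by this one.

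Let $\omega$ be a non-zero right-invariant top form on $\overline G$, viewed as a rational section of $\omega_{W/\A^1}$. Put $\kappa_D=-\ord_D\omega$ and $\kappa_\sigma=1-\ord_\sigma\omega$. Theorem \ref{thm_W}(2) gives
\[
\omega_{X,\orb}^{-1}=\sum_{\alpha\in\cA}\kappa_\alpha[\alpha].
\]
The section $\omega^{-1}$ is an exterior product of vector fields which are regular on $W$ and tangent to the boundary. Hence $\kappa_\alpha\geqslant1$ for every $\alpha$.

In the situation of Theorem \ref{thm_W}(3), let $n(x)\in\N^\cA$ be the vector of intersection multiplicities of the lift of $x\in\cG(K)$ with the $W_\alpha$. If $x$ has residue $\sigma$, the vertical part of $n(x)$ is the indicator of $\sigma$, and $n_D(x)+\theta_D(\sigma)$ is the intersection multiplicity of $x$ with $D$ on $\Xc$. Thus $n_\alpha(x)$ is the local contribution to the height, or to the degree, of $[\alpha]$. It does not depend on $\pi$, and it is invariant under $G(\cO)$ on both sides.

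\subsection{The cone of orbifold effective divisors}

\begin{prop}\label{prop_cone}
The cone $\Eff_\orb(X)$ is generated by the classes $[\alpha]$. Equivalently, its dual is $E^+$.
\end{prop}

\begin{proof}
Let $k=\overline F$. A general member of a covering family meets $\cG$. It is given by a point $x$ of $\cG$ over the function field of a curve, and its class is $\sum_Pn_P(x)\in E^+$. Conversely, let $u\in E^+$ be rational. We construct $x\in G(k(z))$ whose class is a positive multiple of $u$. Its translates under $G$ then form a covering family.

Write $G_k=U\rtimes G^{\rm red}$ with $U$ unipotent, and fix a maximal torus of $G^{\rm red}$. For each geometric component $\overline\alpha$, choose $g_{\overline\alpha}\in G(k((z)))$ whose lift meets the boundary only along $W_{\overline\alpha}$, with multiplicity one. This is possible because $W\to\A^1$ is smooth. By the Cartan decomposition, the image of $g_{\overline\alpha}$ in $G^{\rm red}$ lies in the $G^{\rm red}(k[[z]])$-double coset of $\nu_{\overline\alpha}(z)$, for some cocharacter $\nu_{\overline\alpha}$. We have $\langle m,\nu_{\overline\alpha}\rangle=\ord_{\overline\alpha}m$ for every character $m$ of $\overline G_k$.

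Form a list $(\overline\alpha_i,\nu_i)$ by taking the pair $(\overline\alpha,w\nu_{\overline\alpha})$ exactly $cu_\alpha/[F_\alpha:F]$ times, for each $\overline\alpha$ and each $w$ in the Weyl group. Here $c$ is a sufficiently divisible integer. The linear form $m\mapsto\sum_i\langle m,\nu_i\rangle$ on $X^*(\overline G_k)$ is Galois invariant and vanishes on $X^*(\overline G)_F$, so it is zero. Since $\sum\nu_i$ is also Weyl invariant, it lies in $\varphi(X_*(Z))$ for a suitable $c$.

Choose distinct $z_i\in k$ and put $y=\prod_i\nu_i(z-z_i)$. The image of $y$ in $\cG$ is integral at every point of $\mathbf P^1$ other than the $z_i$, including $\infty$. After multiplying $g_{\overline\alpha_i}(z-z_i)$ on both sides by integral elements, we can write it as $b_iy$ with $b_i\in U(k((z-z_i)))$. Now $H^1(\mathbf P^1,\cO)=0$ and $U$ is a successive central extension of copies of $\Ga$. Hence there is $b\in U(k(z))$ such that $bb_i^{-1}$ is integral at $z_i$ and $b$ is integral elsewhere. The point $x=by$ has the required class.
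\end{proof}

\subsection{Multi-heights}

The group $\cG_v=\cG(F_v)$ is locally compact, and $\cG_v\to\overline G(F_v)$ has finite kernel and open image. For $v\notin S$, let $K_v$ be the image of $G(\cO_v)$. The restricted product of the $\cG_v$ is $\cG_\A=G(\A_F)/\varphi(Z(\A_F))$. The map $\cG(F)\to\cG_\A$ has finite kernel and discrete image $\Lambda$. This is because $\overline G(F)$ is discrete in $\overline G(\A_F)$, and only finitely many classes of $H^1(F,A)$ are unramified outside a given finite set. A subscript $S$ refers to the places in $S$, and a superscript $S$ to the other places.

\begin{definition}
A \emph{system of heights} is a family of continuous maps $h_v:\cG_v\to\R^\cA$ such that:
\begin{enumerate}
\item $h_v=n_v\log q_v$ for almost all $v$;
\item $h_{\sigma,v}$ is bounded, and $h_{D,v}$ differs from a Weil function of $D$ by a bounded function;
\item $\langle m,h_v(x)\rangle=-\log|m(x)|_v$ for $m\in X^*(\overline G)_F$.
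\end{enumerate}
We put $h=\sum_vh_v$ on $\cG_\A$. By the product formula it maps $\cG(F)$ to $E$. This is the multi-height map.
\end{definition}

Every height associated with a class $L\neq0$ has the form $e^{\langle L,h\rangle}$. To see this, start from any family satisfying (1) and (2), and choose a lift $l\in\R^\cA$ of $L$. On $M\oplus\R l$, the family differs from the prescribed local functions by bounded continuous functions, almost all zero. Extend these differences linearly to $\R^\cA$ and subtract them.

The map $h_v$ is proper and its coordinates are bounded below. Moreover $h_v(xg)-h_v(x)$ is bounded when $g$ stays in a compact set, because $\Xc(F_v)$ is compact and the divisors $D$ are invariant.

\subsection{The subgroup attached to a face}\label{ss_face}

Call $J\subset\cA$ \emph{admissible} if it is the support of a non-zero element of $E^+$, and put $E_J=E\cap\R^J$. Since $X$ is proper, no non-zero element of $M$ has non-negative order along all horizontal divisors. By duality, every non-empty $J$ containing the horizontal divisors is admissible. In particular $\cA$ is admissible.

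\begin{lemma}\label{lem_face}
Let $J$ be admissible and put $W^J=W\setminus\bigcup_{\alpha\notin J}W_\alpha$. There is a connected normal subgroup $G_J\supset\varphi(Z)$ of $G$ such that the map $\cG\to Q=G/G_J$ extends to $W^J$, and the fibre $W_J\subset W^J$ above $1\in Q$ has the following properties.
\begin{enumerate}
\item It is smooth over $\A^1$. The complement of $[G_J/Z]\times\A^1$ in it is the union of the prime divisors $W_\alpha\cap W_J$ for $\alpha\in J$. These have the same fields $F_\alpha$ and the same integers $\kappa_\alpha$ as before.
\item Every non-constant regular function on $\overline G_J=G_J/\varphi(Z)$ has a pole along one of these divisors.
\item The orthogonal complement of $X^*(\overline G_J)_F$ in $\R^J$ is $E_J$, and $G_J/R_u(G_J)$ has simply connected derived group.
\end{enumerate}
For $J=\cA$ we have $G_J=G$ and $W_J=W$.
\end{lemma}

\begin{proof}
Let $\mathcal B\subset F[\overline G]$ be the algebra of functions with $\ord_\alpha\geqslant0$ for all $\alpha\in J$. It is stable under left and right translations. It therefore contains the matrix coefficients of each of its finite-dimensional submodules, and hence the determinant $m$ of such a submodule. Pairing $m$ with an element of $E^+$ of support $J$ gives $\ord_\alpha m=0$ on $J$, so $m^{-1}\in\mathcal B$. Thus $\mathcal B$ is a Hopf subalgebra, that is, $\mathcal B=F[Q]$ for a quotient $Q$ of $\overline G$. As $\mathcal B$ is integrally closed in $F[\overline G]$, the kernel of $\overline G\to Q$ is connected. Let $G_J$ be its preimage in $G$.

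The map to $Q$ extends to $W^J$ by normality. It is equivariant, so the action map $G\times W_J\to W^J$ is a $G_J$-torsor. Since $G_J$ is smooth and connected, this gives (1). For the integers $\kappa_\alpha$, note that the quotient of $\omega$ by an invariant form on $Q$ restricts to an invariant form on $\overline G_J$.

Let $V\subset F[\overline G_J]$ be the space of functions without poles on $W_J$. The same torsor shows that $(F[G]\otimes V)^{G_J}=\mathcal B=F[G]^{G_J}$. Since $Q$ is affine, the functor $(F[G]\otimes-)^{G_J}$ is exact and faithful. Hence $V=F$, which is (2).

Finally, $G_J/R_u(G_J)$ is a connected normal subgroup of $G/R_u(G)$. It is thus an almost direct product of a central torus and of some of the simple factors. In particular every character of $\overline G_J$ has a power which extends to $\overline G$. This gives (3).
\end{proof}

\section{Tamagawa measures}\label{s_tamagawa}

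\begin{Notations}\label{not_J}
From here to the end of \S\ref{ss_smooth} we fix an admissible $J$, and we write $G,\cG,W,E$ for $G_J,[G_J/Z],W_J,E_J$. The symbols $\overline G,M,\cG_v,K_v,\Lambda,\omega,du$ refer to this group, $d$ is the dimension of $\cG$, and $\alpha$ runs over $J$. The reader interested only in Theorem \ref{thm_multi} may take $J=\cA$.
\end{Notations}

\subsection{Local volumes and the mass formula}

Let $\mu_v$ be the right Haar measure $|\omega|_v/|A(F_v)|$ on $\cG_v$. For $v\notin S$, let $Y_v\subset\cG_v$ be the set of points which lift to $W(\cO_v)$, that is, those with $n_v\in\N^J$. We equip it with the measure $\tau_v=q^{-\langle\kappa,n_v\rangle}\mu_v$.

The components of $W_\alpha$ over $\cO_v$ correspond to the primes $\fp\mid v$ of $F_\alpha$. The multiplicities of $x\in Y_v$ along the geometric components therefore define ideals $\fa_\alpha(x)$ of $F_\alpha$, of norm $q^{n_\alpha(x)}$. They are invariant under $K_v$ on both sides, and they are all trivial exactly on $K_v$. For a prime $\fp$ of $F_\alpha$ of degree one over $v$, let $Y_\fp$ be the set where $\fa_\alpha=\fp$ and the other ideals are trivial.

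\begin{lemma}\label{lem_local}
We have $\tau_v(K_v)=1+O(q^{-1})$ and $\tau_v(Y_\fp)=q^{-1}+O(q^{-3/2})$. The complement in $Y_v$ of $K_v$ and of the sets $Y_\fp$ has measure $O(q^{-2})$.
\end{lemma}

\begin{proof}
The fibre of $W$ above $t=\pi$ is smooth over $\cO_v$. Its canonical measure gives the residue disc of $y\in W(k_v)$ the mass $q^{-d}/|\Aut(y)|$. By the definition of $\kappa$, the measure $\tau_v$ equals the canonical one on the discs of the untwisted component, and $q^{-1}$ times it on the other discs. We now apply the Lang--Weil estimates, which hold for DM stacks by stratifying them into gerbes over schemes. They give at once the measure of $K_v$.

A geometrically irreducible vertical component carries $q^d+O(q^{d-1/2})$ discs, and $O(q^{d-1})$ of them meet a horizontal divisor. In the untwisted component, a geometrically irreducible horizontal divisor carries $q^{d-1}+O(q^{d-3/2})$ discs, and $O(q^{d-2})$ discs are centred at singular points of the boundary. In a disc centred at a smooth point of the boundary, the multiplicity exceeds one on a proportion $1/q$. The lemma follows.
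\end{proof}

For $J=\cA$, the same description and Theorem \ref{thm_W}(1) give
\[
\tau_v(\cG_v)=\frac{\sharp X(k_v)}{q^{d}}+\frac1q\sum_{\sigma\in\pi_0^*(\mathcal I_\mu X)}\frac{\sharp\,\sigma(k_v)}{q^{\dim\sigma}}.
\]
This extends the mass formula of \cite{Bo1}. It is a form of the orbifold formula of $p$-adic integration \cite{GWZ}.

Fix a non-trivial character $\mathbf e=\prod\mathbf e_v$ of $\A_F/F$, with $\mathbf e_v$ of conductor $\cO_v$ for $v\notin S$.

\begin{lemma}\label{lem_pole}
Let $f\in F[\overline G]$ have a pole along $W_\alpha$, and let $\fp$ be a prime of $F_\alpha$ of degree one over $F$. Then $f$ is integral only on a proportion $O(q^{-1})$ of $Y_\fp$, and the mean of $\mathbf e_v\circ f$ on $Y_\fp$ is $O(q^{-1/2})$.
\end{lemma}

\begin{proof}
Let $j\geqslant1$ be the order of the pole. We may assume that the residue characteristic is large. After discarding a proportion $O(q^{-1})$ of the discs, $f$ is a unit $c$ divided by the $j$-th power of an equation of $W_\alpha$. This proves the first claim.

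Suppose that $\alpha$ is horizontal. Take the equation as a coordinate on the disc and write it as $\pi z$ with $z\in\cO_v^\times$. Then $f=\pi^{-j}cz^{-j}$. If $j=1$, the mean of $\mathbf e_v(f)$ over $z$ is $-1/(q-1)$. If $j\geqslant2$ it is zero, because $cz^{-j}$ has unit derivative in $z$.

Suppose that $\alpha$ is vertical. Then $f=c/t^j$, and $t=\pi$ on our points. The function $f$ is invariant under the action of $\Gm$ on $W$. So the restriction $\overline c$ of $c$ to $W_\alpha$ satisfies $\overline c(\lambda\cdot y)=\lambda^{rj}\overline c(y)$, and in particular $d\overline c\neq0$ wherever $\overline c$ is a unit. If $j\geqslant2$, the mean of $\mathbf e_v(c/\pi^j)$ on each remaining disc is therefore zero. If $j=1$, this function is constant on each disc. Its average over an orbit of $k_v^\times$ is $O(q^{-1/2})$ by the bound for Gauss sums.
\end{proof}

\subsection{Automorphic characters}

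Let $T$ be the largest torus quotient of $G$. The kernel $G^{\rm ssu}$ is an extension of a simply connected semisimple group by a unipotent group. Put
\[
C=T(\A_F)/T(F)\varphi(Z(\A_F)).
\]
Torsors under $G^{\rm ssu}$ are trivial at finite places and satisfy the Hasse principle, and $T(F)$ is dense in $T(F\otimes\R)$ \cite[Chapters 6 and 7]{PR}. Hence $\cG_\A\to C$ is surjective, and its kernel is generated by $\Lambda$ and $G^{\rm ssu}(\A_F)$. The fibres of $\Lambda\backslash\cG_\A\to C$ have finite volume. The formula $\langle m,\log x\rangle=-\sum_v\log|m(x_v)|_v$ defines a surjection $\log:C\to M^\vee$ with compact kernel $C^1$.

The $Z$-torsor $G\times\A^1\to\cG\times\A^1$ extends to $W$, since $Z$ is quasi-trivial and line bundles extend on a smooth stack. The map $G\to T$ is a rational trivialization of the induced $T$-torsor. Its orders along the $W_{\overline\alpha}$ form a Galois equivariant family of cocharacters $\lambda_{\overline\alpha}$ of $T$. Trivializing the $Z$-torsor along the lift of a local point $x$, we find that the valuation of $x$ in $T$ is
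\begin{equation}\label{eq_val}
\sum_{\overline\alpha}n_{\overline\alpha}(x)\lambda_{\overline\alpha}\quad\text{modulo }\varphi(X_*(Z)).
\end{equation}

The $\lambda_{\overline\alpha}$ define a homomorphism from $R=\prod_{\alpha\in J}\Res_{F_\alpha/F}\Gm$ to $T$. By \eqref{eq_val}, the image of $x\in Y_v$ in $C/K_v$ is that of an element of $R(F_v)$ generating the ideals $\fa_\alpha(x)$. A unitary character $\chi$ of $C$ pulls back to Hecke characters $\chi_\alpha$ of the fields $F_\alpha$. If $\chi$ is unramified at $v$, then
\begin{equation}\label{eq_char}
\chi(x)=\prod_{\alpha\in J}\chi_\alpha(\fa_\alpha(x))\qquad(x\in Y_v).
\end{equation}
Let $\fX$ be the group of characters of $C$ which are unramified outside $S$ and have all $\chi_\alpha$ trivial.

\begin{lemma}\label{lem_characters}
\begin{enumerate}
\item The group $\fX$ is finite.
\item Suppose that $\chi$ is unramified outside $S$ and that each $\chi_\alpha$ is an imaginary power of the norm. Then $\chi=\chi_0e^{i\langle m,\log\rangle}$ for a unique pair $(\chi_0,m)\in\fX\times M$.
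\item If $J=\cA$, then $\fX$ does not depend on $S$, and its elements are trivial on $\cG_v$ for $v\notin S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem_face}(2) remains true over $\overline F$ by Galois descent. Applied to characters, it shows that $R\times Z\to T$ is surjective. So the $n$-th power map of $T$ factors through $R\times Z$ for some $n\geqslant1$. The elements of $\fX$ thus have order dividing $n$ and are unramified outside $S$, which gives (1).

In (2), $\chi^n$ is trivial on the adelic points of $T$ of norm one. It therefore equals $e^{in\langle m,\log\rangle}$ for some $m\in M$. The character $\chi_0=\chi e^{-i\langle m,\log\rangle}$ has finite order, and a power of the norm of finite order is trivial. Hence $\chi_0\in\fX$.

If $J=\cA$, every point over $\overline F((z))$ lifts to $W$. By \eqref{eq_val}, $R\times Z\to T$ is then surjective on cocharacters, so its kernel is a torus. By Lang's theorem it is surjective on $\cO_v$-points for $v\notin S$. A character with all $\chi_\alpha$ trivial is thus automatically unramified at $v$, and it is trivial on $Y_v=\cG_v$ by \eqref{eq_char}.
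\end{proof}

\subsection{The Tamagawa number}

Let $\Xi$ be the Galois representation $X^*(\overline G_{\overline F})_\Q$. Let $\Pi$ be the quotient by $\Xi$ of the permutation representation on the $\overline\alpha$. Write $L_S^*(1,\cdot)$ for the leading coefficient at $1$ of an Artin $L$-function without its factors in $S$, and $\Delta_F$ for the absolute discriminant of $F$. We put $\mu_S=\prod_{v\in S}\mu_v$ and
\begin{align*}
\mu^S&=\Delta_F^{-d/2}L_S^*(1,\Xi)^{-1}\prod_{v\notin S}L_v(1,\Xi)\,\mu_v,\\
\tau^S&=\Delta_F^{-d/2}L_S^*(1,\Pi)\prod_{v\notin S}L_v(1,\Pi)^{-1}\tau_v.
\end{align*}
Since $\mu_v(K_v)=q^{-d}|\overline G(k_v)|=L_v(1,\Xi)^{-1}(1+O(q^{-2}))$, the product $\mu=\mu_S\times\mu^S$ is a right Haar measure on $\cG_\A$. By Lemma \ref{lem_local}, $\tau^S$ is a measure on $\prod_{v\notin S}Y_v$ of finite mass $c_S>0$.

By the product formula $\mu$ is left $\Lambda$-invariant. It induces measures on $\Lambda\backslash\cG_\A$, on $C$, and then on $C^1$. We put
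\[
\tau(\cG)=\frac{|A(F)|\,\vol(C^1)}{|\ker(\cG(F)\to\cG_\A)|}.
\]

\begin{definition}\label{def_tamagawa}
Let $J=\cA$. For $v\in S$ put $\tau_v=e^{-\langle\kappa,h_v\rangle}\mu_v$, and let $\tau=\prod_{v\in S}\tau_v\times\tau^S$ on $\Omega=\prod_v\cG_v$. Let $\Omega^\fX$ be the common kernel in $\Omega$ of the elements of $\fX$. The \emph{Tamagawa number} of $X$ is
\[
\tau_\orb(X)=\frac{|\fX|\;\tau(\Omega^\fX)}{\tau(\cG)}.
\]
\end{definition}

The measures $\tau_v$ with $v\in S$ are finite. Indeed, $K_X$ is the pull-back of the log canonical divisor of a klt pair on $\Xc$. On a log resolution, the density of $\tau_v$ is thus locally bounded by a constant times $\prod|z_i|_v^{a_i}$ with all $a_i>-1$. As $\Omega^\fX$ is an open subgroup, we have $0<\tau_\orb(X)<\infty$.

We return to a general $J$. Let $Y^S$ be the set of $g\in\cG_\A^S$ with $g_v\in Y_v$ for all $v\notin S$. For $w\in\R^J$, the notation $w\to\infty$ means $\min_{\alpha\in J}w_\alpha\to+\infty$.

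\begin{lemma}\label{lem_volume}
Let $\Phi\in C_c(\R^J)$ and let $\chi$ be a character of $C$ unramified outside $S$. The integral
\[
I_w(\chi)=\int_{Y^S}\chi(g)\,\Phi(h^S(g)-w)\,e^{-\langle\kappa,h^S(g)\rangle}d\mu^S(g)
\]
is bounded uniformly in $w$ and $\chi$. As $w\to\infty$, it tends to $c_S\int\Phi$ if $\chi\in\fX$, and to $0$ if some $\chi_\alpha$ is not an imaginary power of the norm.
\end{lemma}

\begin{proof}
The image of $e^{-\langle\kappa,h^S\rangle}\mu^S$ under $g\mapsto(\fa_\alpha(g))_\alpha$ is a constant times a multiplicative function of tuples of ideals prime to $S$. By Lemma \ref{lem_local}, it is the Dirichlet convolution of $\prod_\alpha N\fa_\alpha^{-1}$ with a function $\beta$ such that $\sum|\beta(\fd)|<\infty$. By \eqref{eq_char},
\[
I_w(\chi)=\sum_\fd\beta(\fd)\chi(\fd)\sum_\fa\Bigl(\prod_\alpha\frac{\chi_\alpha(\fa_\alpha)}{N\fa_\alpha}\Bigr)\Phi\bigl((\log N(\fa_\alpha\fd_\alpha))_\alpha-w\bigr).
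\]
The inner sum is uniformly bounded. By the theorems of Dedekind and Hecke, $x^{-1}\sum_{N\fa\leqslant x}\chi_\alpha(\fa)$ tends to the residue of the partial zeta function of $F_\alpha$ if $\chi_\alpha=1$, and to $0$ if $\chi_\alpha$ is not a power of the norm. We conclude by dominated convergence. The product of $\sum\beta(\fd)$ with these residues is $c_S$, as one sees by comparing Euler factors.
\end{proof}

\section{Hecke operators attached to the boundary}\label{s_hecke}

Let $\varrho$ be the unitary representation of $\cG_\A$ on $\cH=L^2(\Lambda\backslash\cG_\A)$ by right translations. The subspace of $G^{\rm ssu}(\A_F)$-invariant vectors is $\cH_{\rm ab}=L^2(C)$. Let $\cT_\fp$ be the mean of $\varrho(g)$ over $g\in Y_\fp$. It is a contraction, and its image consists of $K_v$-invariant vectors.

\begin{definition}
A vector $\phi\in\cH$ is \emph{decaying} if there is $\alpha\in J$ such that $\|\cT_\fp\phi\|\to0$ as $\fp$ runs over the primes of $F_\alpha$ of degree one over $F$.
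\end{definition}

We shall use the adelic mixing theorem of Gorodnik, Maucourant and Oh \cite{GMO}, in the form \cite[Theorem 1.8]{GO}. It states that if $H$ is a simply connected, almost $F$-simple group, then the matrix coefficients of the functions of mean zero in $L^2(H(F)\backslash H(\A_F))$ tend to zero at infinity on $H(\A_F)$.

\begin{theorem}\label{thm_decay}
The space $\cH_{\rm ab}^\perp$ is contained in the closed span of the decaying vectors.
\end{theorem}

\begin{proof}
For each normal unipotent subgroup $U_0\subset G$, we prove the assertion for the $U_0(\A_F)$-invariant vectors of $\cH_{\rm ab}^\perp$, by descending induction on $\dim U_0$. These vectors are functions on the adelic points of $G_1=G/U_0$. Let $U$ be the unipotent radical of $G_1$ and $V$ the centre of $U$. For $\xi\in V^*(F)$ put
\[
\phi_\xi(x)=\int_{V(F)\backslash V(\A_F)}\phi(yx)\,\mathbf e(-\xi(y))\,dy.
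\]
The $U_0(\A_F)$-invariant vectors form the orthogonal sum of subrepresentations $\cH[\xi]$, one for each $G(F)$-orbit in $V^*(F)$. Let $G_\xi\subset G_1$ be the stabilizer of $\xi$. The map $\phi\mapsto\phi_\xi$ identifies $\cH[\xi]$ with the square-integrable functions on $G_\xi(F)Z(\A_F)\backslash G_1(\A_F)$ which transform by $\mathbf e\circ\xi$ under $V(\A_F)$ on the left. In each case below it suffices to treat a unit vector $\phi$ which is $K_v$-invariant for almost all $v$, and we take $v$ large.

\smallskip
\emph{Case 1: $\xi$ is not fixed by $G$.} By density we may assume that $\phi_\xi$ has compact support. For $y\in V(F_v)$ we have $\phi_\xi(xy)=\mathbf e_v(\xi(\Ad(x_v)y))\phi_\xi(x)$. So for large $v$ the spectral measure of $\phi$ under $V(F_v)$ is the $K_v$-invariant probability measure on $\xi\circ\Ad(K_v)$. Let $P$ be the projection onto the $V(\cO_v)$-invariant vectors. Then $\|P\varrho(g)\phi\|^2$ is the proportion of $k\in K_v$ for which $\xi\circ\Ad(kg^{-1})$ is integral.

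The map $g\mapsto\xi\circ\Ad(g^{-1})$ is not constant. By Lemma \ref{lem_face}(2), it has a pole along some $W_\alpha$. Since $\cT_\fp=P\cT_\fp$ and $Y_\fp$ is right $K_v$-invariant, Lemma \ref{lem_pole} gives $\|\cT_\fp\phi\|^2=O(q^{-1})$.

\smallskip
Now suppose that $\xi$ is fixed by $G$. Then $V(\A_F)$ acts on $\cH[\xi]$ by $\mathbf e\circ\xi$, and $\ker\xi$ is normal in $G_1$. If $\ker\xi\neq0$, the induction hypothesis applies. Otherwise either $U$ is trivial, or $\xi$ identifies $V$ with a central subgroup $\Ga$ of $G_1$.

\smallskip
\emph{Case 2: $V=\Ga$ and $U\neq V$.} Let $\fv\subsetneq\fv_2$ be the centre and the second centre of the Lie algebra of $U$. The action of $G$ on $\fv_2$ is non-trivial. By Lemmas \ref{lem_face}(2) and \ref{lem_pole}, there is $\alpha$ such that $\Ad(g)\fv_2(\cO_v)\not\subset\fv_2(\cO_v)$ for all $g\in Y_\fp$ outside a proportion $O(q^{-1})$.

Fix such a $g$, and choose a non-integral $y\in\Ad(g)\fv_2(\cO_v)$ with $\pi y$ integral. The vector $\varrho(g)\phi$ is invariant under $\exp(\cO_vy)$. Let $\eta$ be its projection onto the $U(\cO_v)$-invariant vectors. Then
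\[
\|\eta\|^2=\langle\varrho(g)\phi,\eta'\rangle,\qquad\text{where }\eta'=\int_{\cO_v}\varrho(\exp ay)\eta\,da.
\]
If $y$ is integral modulo $\fv$, then $\varrho(\exp ay)\eta=\mathbf e_v(az)\eta$ for some $z\notin\cO_v$, so $\eta'=0$. If not, then $\varrho(\exp ay)\eta$ is an eigenvector of $U(\cO_v)$, with character $x\mapsto\mathbf e_v(a[\log x,y])$. The bracket embeds $\fv_2/\fv$ in the dual of the Lie algebra of $U$, and this remains true modulo $\pi$. So these characters are distinct for distinct $a$ modulo $\pi$, and $\|\eta'\|\leqslant q^{-1/2}\|\eta\|$. In both cases $\|\eta\|\leqslant q^{-1/2}$. Hence $\|\cT_\fp\phi\|=O(q^{-1/2})$.

\smallskip
We are left with $U=V$. Then $G_1$ is the direct product of $V$ and a reductive group, whose derived group is a product of simply connected, almost $F$-simple groups $H$.

\smallskip
\emph{Case 3: $\phi$ is orthogonal to the $H(\A_F)$-invariant vectors for some $H$.} For almost every $x$, the function $y\mapsto\phi(yx)$ has mean zero on $H(F)\backslash H(\A_F)$. Right translation of $\phi$ by $k\in H(\A_F)$ translates this function by $xkx^{-1}$. By mixing and dominated convergence, $\langle\varrho(k)\phi,\phi\rangle\to0$ as $k\to\infty$ in $H(\A_F)$. In particular the supremum $\delta_v$ of its modulus on $H(F_v)\setminus H(\cO_v)$ tends to zero as $q_v$ grows.

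The map $G\to H^{\rm ad}$ is not constant. As above, there is $\alpha$ such that the image of $g\in Y_\fp$ lies outside $H^{\rm ad}(\cO_v)$, except on a proportion $O(q^{-1})$. For such $g$, the Cartan decomposition shows that $H(\cO_v)\cap gH(\cO_v)g^{-1}$ has index at least $q$ in $H(\cO_v)$. If $P$ is the projection onto the $H(\cO_v)$-invariant vectors, we get
\[
\|P\varrho(g)\phi\|^2=\int_{H(\cO_v)}\langle\varrho(g^{-1}kg)\phi,\phi\rangle\,dk\leqslant q^{-1}+\delta_v.
\]
So $\phi$ is decaying.

\smallskip
\emph{Case 4: $\phi$ is invariant under every $H(\A_F)$.} If $V$ is trivial, such vectors lie in $\cH_{\rm ab}$. Otherwise $\phi=(\mathbf e\circ f)\phi_0$, where $f:G\to V=\Ga$ is the projection and $\phi_0\in\cH_{\rm ab}$. All elements of $Y_\fp$ have the same image in $C/K_v$, so they act in the same way on $\phi_0$. Therefore $\|\cT_\fp\phi\|$ is the modulus of the mean of $\mathbf e_v\circ f$ on $Y_\fp$. Choose $\alpha$ along which $f$ has a pole, and apply Lemma \ref{lem_pole}.
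\end{proof}

For $\Psi\in C_c(\cG_S\times\R^J)$ and $w\in\R^J$, define a function on $\cG_\A$ by
\[
\Psi_w(g)=\Psi(g_S,h^S(g)-w)\,e^{-\langle\kappa,h^S(g)\rangle}\,\mathbf 1_{Y^S}(g^S),
\]
and put $\varrho(\Psi_w)=\int\Psi_w(g)\varrho(g)\,d\mu(g)$.

\begin{cor}\label{cor_decay}
Let $\Psi=f\otimes\Phi$ and $\phi\in\cH_{\rm ab}^\perp$. Then $\|\varrho(\Psi_w)\phi\|\to0$ as $w\to\infty$.
\end{cor}

\begin{proof}
By Lemma \ref{lem_volume}, $\|\Psi_w\|_1$ is bounded and tends to a limit $c$. By Theorem \ref{thm_decay}, we may thus assume that $\phi$ is a unit vector decaying at $\alpha$.

Let $\mathcal P$ be a finite set of places outside $S$, and normalize $\prod_{v\in\mathcal P}\tau_v$ to be a probability measure. Let $\Pr(\fa)$ be the probability that the tuple of ideals at $\mathcal P$ equals $\fa=(\fa_v)_{v\in\mathcal P}$. Let $\cT_\fa$ be the mean of $\varrho$ on the corresponding set. It is a product of commuting contractions, one for each $v\in\mathcal P$. We have
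\[
\varrho(\Psi_w)=\sum_\fa\Pr(\fa)\,\varrho(\Psi'_{w-\log N\fa})\,\cT_\fa.
\]
Here $\Psi'_w$ is a constant multiple of the function analogous to $\Psi_w$ on the adelic group without the places of $\mathcal P$. By Lemma \ref{lem_volume} for $S\cup\mathcal P$, the norm $\|\Psi'_w\|_1$ is bounded and converges. Its limit is $c$, because the $L^1$-norms satisfy the same identity. Hence
\[
\limsup_{w\to\infty}\|\varrho(\Psi_w)\phi\|\leqslant c\sum_\fa\Pr(\fa)\|\cT_\fa\phi\|.
\]

Let $\epsilon>0$. Take for $\mathcal P$ a set of places lying below primes $\fp$ of $F_\alpha$ of degree one with $\|\cT_\fp\phi\|\leqslant\epsilon$. The sum of $1/q_v$ over all such places diverges. The events $\fa_v=\fp$ are independent, with probabilities $\gg1/q_v$. So if $\mathcal P$ is large enough, one of them occurs with probability at least $1-\epsilon$. The right-hand side is then at most $2c\epsilon$.
\end{proof}

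\section{Multi-height distribution of rational points}\label{s_count}

\subsection{Counting with a test function}\label{ss_smooth}

Let $\cG_S^\fX$ be the common kernel of $\fX$ in $\cG_S$. For $x\in\cG_S$, let $E_x$ be the set of $u\in\R^J$ such that $\langle m,u\rangle+\langle m,\log x\rangle=0$ for all $m\in M$. It is a translate of $E$.

\begin{theorem}\label{thm_core}
Let $\Psi\in C_c(\cG_S\times\R^J)$. As $w\to\infty$ in $E$,
\[
\frac1{|A(F)|}\sum_{x\in\cG(F)}\Psi_w(x)\longrightarrow\frac{c_S|\fX|}{\tau(\cG)}\int_{\cG_S^\fX}\int_{E_x}\Psi(x,u)\,du\,d\mu_S(x).
\]
\end{theorem}

\begin{proof}
First let $\Psi=f\otimes\Phi$ with $\Phi$ smooth. Let $a=a_S\otimes\mathbf 1_{K^S}$ be a non-negative continuous function of integral one on $\cG_\A$, with $a_S$ supported near $1$. Put $\phi(x)=\sum_{\gamma\in\Lambda}a(\gamma x)$. The function $\Psi_w$ is invariant under $K^S$ on both sides, so unfolding gives
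\begin{equation}\label{eq_unfold}
\langle\varrho(\Psi_w)\phi,\phi\rangle=\sum_{\gamma\in\Lambda}(f_a\otimes\Phi)_w(\gamma),
\end{equation}
where
\[
f_a(x)=\iint f(y_S^{-1}xy'_S)\,a(y)a(y')\,\delta(y)\,d\mu(y)\,d\mu(y')
\]
and $\delta$ is the modular character.

As the support of $a_S$ shrinks, $f_a$ tends to $f$ uniformly, with supports in a fixed compact set. For fixed $a$, the left-hand side of \eqref{eq_unfold} is bounded in $w$. Every test function is dominated by some $f_a\otimes\Phi$. Hence $\sum_\Lambda|\Psi_w|\ll\sup|\Psi|$, uniformly in $w$, for all $\Psi$ supported in a given compact set. By uniform approximation, it is therefore enough to treat $\Psi=f\otimes\Phi$, to compute the limit of \eqref{eq_unfold}, and then to shrink the support of $a_S$.

By Corollary \ref{cor_decay}, the component of $\phi$ in $\cH_{\rm ab}^\perp$ contributes $o(1)$. By the Plancherel formula on $C$, the other component contributes
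\[
\int_{\widehat C}\Bigl(\int_{\cG_S}f\chi\,d\mu_S\Bigr)I_w(\chi)\,|\widehat a(\chi)|^2\,d\chi,\qquad\widehat a(\chi)=\int a\chi\,d\mu.
\]
The measure $|\widehat a|^2d\chi$ is finite and is carried by the characters unramified outside $S$. We apply dominated convergence. By Lemmas \ref{lem_characters} and \ref{lem_volume}, only the characters $\chi=\chi_0e^{i\langle m,\log\rangle}$ with $\chi_0\in\fX$ survive. For these, $\langle m,\log g\rangle=\langle m,h^S(g)-w\rangle$ on $Y^S$, since $w\in E$. So $I_w(\chi)$ tends to $c_S\int\Phi(u)e^{i\langle m,u\rangle}du$, and the limit of \eqref{eq_unfold} is
\[
\frac{c_S}{\vol(C^1)}\sum_{\chi_0\in\fX}\int_M\Bigl(\int_{\cG_S\times\R^J}\Psi(x,u)\chi_0(x)e^{i\langle m,u\rangle+i\langle m,\log x\rangle}\Bigr)|\widehat a(\chi)|^2\,dm.
\]
Here $dm$ is dual to the measure on $M^\vee$.

The inner integral decreases rapidly in $m$, because $\Phi$ is smooth and $M\to\R^J$ is injective. As the support of $a_S$ shrinks, $\widehat a(\chi)$ tends to $1$ boundedly. Fourier inversion on $M$ and orthogonality on $\fX$ give the stated integral. The definition of $\tau(\cG)$ accounts for the passage from $\Lambda$ to $\cG(F)$.
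\end{proof}

\subsection{Upper bounds}

We drop the convention of Notations \ref{not_J}, so that $\cG$ and $E$ have their original meaning. Let $l=\kappa+\varepsilon$ with $\varepsilon\in\R_{\geqslant0}^\cA$, and let $J=\{\alpha\mid\varepsilon_\alpha=0\}$. For $\Theta\subset\cG(F)$ put
\[
\|\Theta\|=\sum_{j\in\Z^{\cA\setminus J}}\ \sup_{i\in\Z^J}\ \sum_{\substack{x\in\Theta\\h(x)\in(i,j)+[0,1[^\cA}}e^{-\langle l,h(x)\rangle}.
\]
Given a compact set $\cK\subset\cG_S$, call $x$ \emph{regular} if $x_S\in\cK$ and $n_v(x)\in\N^J$ for all $v\notin S$.

\begin{lemma}\label{lem_tight}
We have $\|\cG(F)\|<\infty$. For each $\eta>0$ and each sufficiently large $S$, there is a compact set $\cK$ such that the set $\Theta$ of irregular points satisfies $\|\Theta\|\leqslant\eta$.
\end{lemma}

\begin{proof}
Fix a compact neighbourhood $\mathcal U$ of $1$ in $\cG_\A$ whose component is $K_v$ at almost every place. The sets $x\mathcal U$, for $x\in\cG(F)$, have the same measure and overlap boundedly. On $x\mathcal U$, each $h_v$ differs from $h_v(x)$ by $O(1)$, and almost all of them are equal to $h_v(x)$. So the sum over a cube is bounded by a constant times the mass of a larger cube for the measure $h_*(e^{-\langle l,h\rangle}\mu)$.

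This measure is a convolution over the places. For $\alpha\notin J$, the sets $Y_\fp$ now have mass $O(q^{-1-\varepsilon_\alpha})$, which is summable. As in Lemma \ref{lem_volume}, the measure is therefore $\beta*\zeta$, where $\beta$ has finite total variation and
\[
\zeta=\sum_{(\fa_\alpha)_{\alpha\in J}}\Bigl(\prod_{\alpha\in J} N\fa_\alpha^{-1}\Bigr)\delta_{(\log N\fa_\alpha)_\alpha}.
\]
The measure $\zeta$ is carried by $\R^J$ and has bounded mass on unit cubes. Hence $\|\cG(F)\|$ is at most a constant times the total variation of $\beta$.

If we restrict the factor at one place $v$ to a set of mass $\eta_v$, the same decomposition holds with total variation $O(\eta_v)$, uniformly in $v$. The masses of the sets $\{n_v\notin\N^J\}$ are summable, so their sum over $v\notin S$ is small when $S$ is large. Once $S$ is fixed, the masses of the sets $\{|h_v|>c\}$, for $v\in S$, tend to zero as $c$ grows. Since $h_v$ is proper, the lemma follows.
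\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm_multi}]
Take $J=\cA$ and $l=\kappa$. For $\Phi\in C_c(\R^\cA)$ and $f\in C_c(\cG_S)$, apply Theorem \ref{thm_core} to
\[
\Psi(x,u)=f(x)\,e^{-\langle\kappa,h_S(x)\rangle}\,\Phi(h_S(x)+u).
\]
Lemma \ref{lem_tight} allows us to let $f$ increase to $1$, uniformly in $w$. As $w\to\infty$ in $E$, we obtain
\begin{equation}\label{eq_multi}
\frac1{|A(F)|}\sum_{x\in\cG(F)}e^{-\langle\kappa,h(x)\rangle}\Phi(h(x)-w)\longrightarrow\tau_\orb(X)\int_E\Phi\,du.
\end{equation}
By Proposition \ref{prop_cone}, and since $\cA$ is admissible, all coordinates of $u_0$ are positive. It remains to take $w=\log(B)u_0$, and to approximate $e^{\langle\kappa,u\rangle}\mathbf 1_{\mathrm D}(u)$ on $E$ from above and below by continuous functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Since all $\kappa_\alpha$ are positive, $\omega_{X,\orb}^{-1}$ is big and $a=a(L)>0$. The class $aL-\omega_{X,\orb}^{-1}$ cuts out a face of $E^+$ of dimension $b=b(L)\geqslant1$. Let $J$ be the support of a point in the relative interior of this face. Then $J$ is admissible, the face is $E_J^+=E^+\cap\R^J$, and $\dim E_J=b$. By strict complementarity in linear programming, the class is represented by a vector $\varepsilon\in\R_{\geqslant0}^\cA$ which vanishes exactly on $J$.

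Put $l=\kappa+\varepsilon$ and $\ell=a\log B$, and choose the system of heights so that $H^a=e^{\langle l,h\rangle}$. For $\Theta\subset\cG(F)$ put
\[
\mathcal N(\Theta,\ell)=e^{-\ell}\ell^{1-b}\,\sharp\{x\in\Theta\mid\langle l,h(x)\rangle\leqslant\ell\}.
\]
We must show that $\mathcal N(\cG(F),\ell)$ has a finite positive limit.

\smallskip
\emph{Step 1: an upper bound.} The vectors $h(x)$ lie in $E$ and their coordinates are bounded below. As $L$ is big, this implies $\langle l,h(x)\rangle\geqslant c_1|h(x)|-c_2$ with $c_1>0$. Fix $j\in\Z^{\cA\setminus J}$ and an integer $n$. Consider the cubes with corner $(i,j)$ which contain some $h(x)$ with $\langle l,h(x)\rangle\in[n,n+1]$. The difference of two such corners has size $O(1+|n|)$, and it lies within $O(1)$ of $E_J\cap l^\perp$, which has dimension $b-1$. So there are $O((1+|n|)^{b-1})$ such cubes. Summing over $j$ and $n\leqslant\ell$, we get
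\begin{equation}\label{eq_upper}
\mathcal N(\Theta,\ell)\ll\|\Theta\|\qquad(\ell\geqslant1).
\end{equation}

\emph{Step 2: one coset.} Let $\cG_J=[G_J/Z]$ and $\gamma\in\cG(F)$. Take $S$ so large that $\gamma\in K_v$ for $v\notin S$. For $f\in C_c(\cG_S)$ with $0\leqslant f\leqslant1$, consider the measure
\[
\nu=\frac1{|A(F)|}\sum_xf(x_S)\,e^{-\langle l,h(x)\rangle}\,\delta_{h(x)},
\]
where $x$ runs over the points of $\gamma\cG_J(F)$ with $n_v(x)\in\N^J$ for all $v\notin S$. It has bounded mass on unit cubes, and it is carried by a bounded neighbourhood of $E_J^+$.

For these points $h^S(x)=h^S(\gamma^{-1}x)\in\R^J$, and $l=\kappa$ on $\R^J$. So Theorem \ref{thm_core} for $\cG_J$ applies. It shows that the translates $\nu(\cdot+w)$ converge vaguely, as $w\to\infty$ in $E_J$, to an $E_J$-invariant measure $\nu_\infty$. This measure is non-zero if $\gamma=1$ and $f(1)>0$.

Choose a non-negative $\vartheta\in C_c(\R^\cA)$ with $\int_{E_J}\vartheta(u-w)\,dw=1$ for $u$ in the supports of $\nu$ and $\nu_\infty$. Then
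\[
\int_{\langle l,u\rangle\leqslant\ell}e^{\langle l,u\rangle}d\nu(u)=\int_{E_J}e^{\langle l,w\rangle}g_w(\ell-\langle l,w\rangle)\,dw,
\]
where
\[
g_w(y)=\int_{\langle l,u\rangle\leqslant y}\vartheta(u)e^{\langle l,u\rangle}\,d\nu(u+w).
\]
The functions $g_w$ are uniformly bounded. They vanish for $y$ below a fixed bound, and for $w$ outside a bounded neighbourhood of $E_J^+$. The level sets of $l$ are $\nu_\infty$-negligible. So, as $w\to\infty$, $g_w(y)$ tends to the analogous integral $g_\infty(y)$ for $\nu_\infty$.

For fixed $y$, the slice $\langle l,w\rangle=\ell-y$ of that neighbourhood has volume $\sim c_3\ell^{b-1}$, where $c_3>0$ is the volume of the slice $\langle l,w\rangle=1$ of $E_J^+$. Outside a proportion $o(1)$ of this slice we have $\min_{\alpha\in J}w_\alpha\geqslant\sqrt\ell$. Dominated convergence gives
\begin{equation}\label{eq_slice}
e^{-\ell}\ell^{1-b}\int_{\langle l,u\rangle\leqslant\ell}e^{\langle l,u\rangle}d\nu(u)\longrightarrow c_3\int_\R e^{-y}g_\infty(y)\,dy.
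\end{equation}
If $S$ and $\cK$ are as in Lemma \ref{lem_tight} and $f=1$ on $\cK$, then by \eqref{eq_upper} the left-hand side is $\mathcal N(\gamma\cG_J(F),\ell)+O(\eta)$. As $\eta$ is arbitrary, $\mathcal N(\gamma\cG_J(F),\ell)$ converges. Its limit is positive for $\gamma=1$.

\smallskip
\emph{Step 3: all cosets.} By Lemma \ref{lem_face}, the images of the regular points in the affine group $Q=G/G_J$ are $S$-integral and bounded at the places of $S$. So the regular points lie in finitely many cosets of $\cG_J(F)$. By \eqref{eq_upper} and Lemma \ref{lem_tight}, all other cosets together contribute $O(\eta)$. Hence $\mathcal N(\cG(F),\ell)$ converges to a finite positive limit.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_multi}]
For $L=\omega_{X,\orb}^{-1}$ we have $a=1$ and $J=\cA$. By \eqref{eq_multi}, the computation of Step 2 applies with $f=1$ and $\nu_\infty=\tau_\orb(X)\,du$. The limit in \eqref{eq_slice} is then $c_3\tau_\orb(X)$. Finally, $(b-1)!\,c_3=\int_{E^+}e^{-\langle\kappa,u\rangle}du$.
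\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_fano}]
The class $L$ is represented by $\kappa+\varepsilon$, where $\varepsilon_D=0$ and $\varepsilon_\sigma=\age(\sigma)+\gamma(\sigma)-1\geqslant0$. In particular it is big. The zero set $J$ of $\varepsilon$ is non-empty and contains the horizontal divisors, so it is admissible and $M\to\R^J$ is injective. Therefore $a(L)=1$ and $b(L)=\dim E_J=|J|-\dim M=\rho(X)+j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} V. Batyrev and Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990).

\bibitem{BT} V. Batyrev and Yu. Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. \textbf{7} (1998).

\bibitem{Bo1} N. Bongiorno, \emph{Multi-height distribution of rational points of split toric stacks}, arXiv preprint, 2025.

\bibitem{Bo2} N. Bongiorno, \emph{The multi-height distribution implies the Batyrev--Manin principle}, arXiv:2603.13938.

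\bibitem{BV} G. Bresciani and A. Vistoli, \emph{An arithmetic valuative criterion for proper maps of tame algebraic stacks}, Manuscripta Math. \textbf{173} (2024).

\bibitem{CLT} A. Chambert-Loir and Yu. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. \textbf{148} (2002).

\bibitem{Da} R. Darda, \emph{Rational points of bounded height on weighted projective stacks}, thesis, Paris, 2021.

\bibitem{DY1} R. Darda and T. Yasuda, \emph{The Batyrev--Manin conjecture for DM stacks}, J. Eur. Math. Soc., published online 2024; arXiv:2207.03645.

\bibitem{DY2} R. Darda and T. Yasuda, \emph{The Manin conjecture for toric stacks}, arXiv:2311.02012.

\bibitem{DY3} R. Darda and T. Yasuda, \emph{Torsors for finite group schemes of bounded height}, J. Lond. Math. Soc. \textbf{108} (2023).

\bibitem{DL} U. Derenthal and D. Loughran, \emph{Singular del Pezzo surfaces that are equivariant compactifications}, J. Math. Sci. \textbf{171} (2010).

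\bibitem{ESZ} J. Ellenberg, M. Satriano and D. Zureick-Brown, \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, Forum Math. Sigma \textbf{11} (2023).

\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993).

\bibitem{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989).

\bibitem{GMO} A. Gorodnik, F. Maucourant and H. Oh, \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem{GO} A. Gorodnik and H. Oh, \emph{Rational points on homogeneous varieties and equidistribution of adelic periods}, Geom. Funct. Anal. \textbf{21} (2011); arXiv:0803.1996.

\bibitem{GWZ} M. Groechenig, D. Wyss and P. Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. \textbf{33} (2020).

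\bibitem{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986).

\bibitem{LS} D. Loughran and T. Santens, \emph{Malle's conjecture and Brauer groups of stacks}, arXiv:2412.04196.

\bibitem{MT} J. Martens and M. Thaddeus, \emph{Compactifications of reductive groups as moduli stacks of bundles}, Compos. Math. \textbf{152} (2016).

\bibitem{Pe1} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995).

\bibitem{Pe2} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in Arakelov Geometry and Diophantine Applications, Springer, 2021.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{SU} M. Satriano and J. Usatine, \emph{Beyond twisted arcs: a McKay correspondence for reductive groups}, arXiv:2309.11434.

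\bibitem{STT} J. Shalika, R. Takloo-Bighash and Yu. Tschinkel, \emph{Rational points on compactifications of semi-simple groups}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{ST} J. Shalika and Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of unipotent groups}, Comm. Pure Appl. Math. \textbf{69} (2016).

\bibitem{TTT} R. Takloo-Bighash, S. Tanimoto and Yu. Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\bibitem{Ya} T. Yasuda, \emph{Motivic integration over wild Deligne--Mumford stacks}, arXiv:1908.02932.

\end{thebibliography}

\end{document}
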